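\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Remark}{Remark}
\newtheorem{Assumption}{Assumption}
\renewcommand{\theAssumption}{\Alph{Assumption}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{^{\rm T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{center}
{\LARGE The Limits of Bias Correction:\\[2pt] Exact Unbiasedness through Complex Identification}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
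\end{center}

\begin{abstract}
Bias correction can gain several powers of the sample size $n$, and in special cases it removes the bias altogether. We determine when complete removal is possible, for every rationally parametrized Gaussian, multinomial or Poisson model and every algebraic function of its parameter. An unbiased estimator exists if and only if the function remains identified, up to a finite order, when the parameter is allowed to be complex. In that case there are estimators that are exactly unbiased for all large $n$ and asymptotically efficient outside a proper algebraic set. Otherwise, every sequence of estimators of at most exponential size has bias at least $e^{-Cn}$, and in regular models an efficient estimator has bias at most $e^{-cn}$. No intermediate rate occurs. The proof rests on a composite function theorem for holomorphic functions of polynomial growth. As an application, we exhibit a globally identified path model in which a causal effect has no unbiased estimator, for a reason that is invisible at real parameter values.
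\end{abstract}

\section{Introduction}

Bias matters whenever estimates are averaged, inserted in variance formulas or used to simulate from a fitted model. Many methods reduce it, among them adjusted score equations (Firth, 1993), indirect inference (Gouri\'eroux et al., 1993) and the iterative bootstrap (Kuk, 1995). Zhang et al.\ (2022) study the Just Identified iNdirect Inference estimator (JINI), which matches an initial estimator to its expectation under the model. They give bias orders between $n^{-1}$ and $n^{-3}$, and zero bias for large $n$ when a consistent initial estimator has a bias that is affine in the parameter. An earlier preprint (Guerrier et al., 2020) had put forward zero bias at large finite $n$ for general parametric models. Behind these results lies a question about the model and not about any one method. How small can the bias be made without losing efficiency, and when can it be made zero?

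The answer is understood at two extremes. In a full exponential family, unbiased estimators are found by inverting a Laplace transform. In a model with a point where identification breaks down, they typically do not exist. Most structured models lie in between: they are curved, and they are regular on the parameter set of interest. We answer the question for the algebraic ones, a class that contains structural equation, factor, variance component, errors-in-variables, latent class and misclassification models.

\subsection{A Motivating Example}\label{sec:motiv}

Let $\pi(\theta)=\theta+\theta^3$ with $\theta\in[1,2]$, and consider the models in Table~\ref{tab:motiv}. In each of them a sample moment has expectation $\pi(\theta)$, the function $\pi$ is smooth with $\pi'\ge1$, and JINI built on that moment is efficient. Nothing in the usual regularity conditions separates the three models. Yet $\theta$ has an exactly unbiased and efficient estimator in the third one only. The difference is caused by the critical points $\pm i/\sqrt3$ of $\pi$, which the third model cannot reach. Details are in Section~\ref{sec:scalar}.

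\begin{table}[h]
\centering
\caption{Three regular models with the same binding function.}\label{tab:motiv}
\begin{tabular}{lll}
\toprule
Model & Initial estimator & Smallest bias for $\theta$\\
\midrule
$\mathcal N(\pi(\theta),1)$ & $n^{-1}\sum X_i$ & exponentially small, never zero\\
$\mathcal N(0,1+\pi(\theta))$ & $n^{-1}\sum X_i^2-1$ & exponentially small, never zero\\
$\mathcal N(0,\pi(\theta))$ & $n^{-1}\sum X_i^2$ & zero for all large $n$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Main Results and Contributions}

We introduce \emph{complex identification}, which is the usual notion of identification, including its infinitesimal forms, applied to complex parameter values. Theorem~\ref{thm:main} shows that it is necessary and sufficient for an algebraic function of the parameter to have an unbiased estimator. It also shows that exact unbiasedness then costs no first-order efficiency, except on a proper algebraic set. The model need not be identified as a whole, and it may have singularities.

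Theorem~\ref{thm:exp} treats all remaining cases. The bias cannot decay faster than exponentially, and in regular models an efficient estimator achieves exponential decay. The optimal bias is therefore either zero or exponential in $n$, and the geometry of the model decides which.

The main step is Theorem~\ref{thm:comp}, a result in complex analysis. It shows that pointwise conditions of a fixed finite order suffice to extend a function from the complexified model to the surrounding exponential family with polynomial growth. This growth is what allows the extension to be realized as an expectation.

\subsection{Related Work}

Halmos (1946) showed that unbiasedly estimable functionals are polynomial in the distribution. Barankin (1949) characterized estimability at a fixed $n$ by an infinite family of inequalities. Laplace inversion in full exponential families goes back at least to Washio et al.\ (1956), see also Olkin and Pratt (1958), and Portnoy (1977) proved that the resulting estimators are efficient. The closest work on curved families is that of Wijsman (1958), Kagan and Palamodov (1967) and Linnik (1968). They use polynomial relations and several complex variables to describe similar tests, unbiased estimators of zero and minimum variance estimators. We follow their idea of complexifying the model. To our knowledge, no criterion for the existence of an unbiased estimator in this generality, and no gap theorem for the bias, has appeared before.

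On the negative side, Liu and Brown (1993) and Hirano and Porter (2015) derive impossibility from singularities at real parameter values, and Kamath et al.\ (2023) use real analytic continuation of expectations. Doss and Sethuraman (1989) show that, for fixed $n$, approaching an unattainable unbiasedness forces the variance to diverge. Higher-order corrections for smooth functionals are developed by Koltchinskii (2022) and by Chang and Kuchibhotla (2026). Our exponential upper bound uses the standard method of polynomial approximation and is included to match the lower bound.

Extension and division with polynomial growth were studied by Siu (1970) and Bj\"ork (1974). Our setting differs in that the set from which we extend is a possibly singular analytic component of an algebraic set, and the other components may cross it. We take the notion of a formal composite and the induction over strata from the smooth theory of Glaeser (1963) and Bierstone and Milman (1982).

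\subsection{Organization}

Section~\ref{sec:def} defines complex identification. Sections~\ref{sec:pos} and~\ref{sec:neg} treat the cases where it holds and where it fails. Section~\ref{sec:app} gives applications and Section~\ref{sec:concl} concludes. The assumptions are stated and discussed in Section~\ref{sec:cond}. The main proofs are in the supplementary materials.

\section{Complex Identification}\label{sec:def}

We observe independent $X_1,\dots,X_n$ from $F_\theta=P_{\eta(\theta)}$, where $\theta$ lies in a connected open set $U\subset\R^p$. The \emph{ambient family} $\{P_y:y\in Y_0\}$, with $Y_0\subset\R^d$, is the unrestricted Gaussian, multinomial or Poisson family, or a product of these (Assumption~\ref{as:amb}). The map $\eta$ is rational and the target $\psi(\theta)$ is algebraic (Assumption~\ref{as:alg}). We fix a compact set $\Theta\subset U$ with nonempty interior and measure the bias of an estimator $\delta_n$ by
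\[
B_n=\sup_{\theta\in\Theta}\big|\E_{\eta(\theta)}(\delta_n)-\psi(\theta)\big|.
\]
A sequence $(\delta_n)_{n\ge n_0}$ is \emph{moderate} if for each $y\in Y_0$ there is $C_y$ with $\E_y|\delta_n|\le C_y^n$ for all $n\ge n_0$. Every uniformly bounded sequence is moderate, and so is JINI on a compact parameter space. Let $\bar\ell_n(\theta)$ be the average score and $I(\theta)$ the Fisher information. The sequence is \emph{efficient at $\theta$} if, for some $v$ with $I(\theta)v=\nabla\psi(\theta)$,
\[
\E_{\eta(\theta)}\big\{\delta_n-\psi(\theta)-v\T\bar\ell_n(\theta)\big\}^2=o(1/n).
\]
It is then asymptotically normal, and its mean squared error attains the Cram\'er--Rao bound to first order.

The formula for the ambient density $p_y$ makes sense, and is integrable, on the convex domain
\[
Y=\{y\in\C^d:\re\Sigma\text{ is positive definite}\},
\]
where $\Sigma$ is the covariance matrix of the Gaussian part. If there is no Gaussian part, then $Y=\C^d$. For an estimator $\delta$ that is integrable under the ambient family, the function $G(y)=\int\delta\,p_y^{\otimes n}$ is holomorphic on $Y$. Unbiasedness says that
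\begin{equation}\label{eq:comp}
\psi=G\circ\eta
\end{equation}
on $\Theta$, and this identity persists under analytic continuation. It therefore holds on $D_0$, the connected component containing $U$ of the set of $\theta\in\C^p$ at which the denominators of $\eta$ do not vanish and $\eta(\theta)\in Y$.

We must also account for distributions that arise as limits, for instance when a coefficient diverges while an instrument becomes weak. By Hironaka (1964), there is a smooth projective variety $\overline\M$, containing as a dense open subset the part of $\C^p$ where the denominators do not vanish, such that $\eta$ extends to a morphism $\overline\M\to\mathbb P^d$. Put $\M=\eta^{-1}(\C^d)$. The \emph{complex parameter space} $D$ is the connected component of $\eta^{-1}(Y)\subset\M$ that contains $U$. The map $\eta:D\to Y$ is proper, and $D_0$ is obtained from $D$ by removing a proper analytic subset. We say that a function vanishes to order $K$ at a point if all its derivatives of order less than $K$ vanish there.

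\begin{Definition}
A holomorphic function $\psi$ on $D$ is \emph{composite to order $K$} if, for every $z\in Y$, there is a polynomial $P$ such that $\psi-P\circ\eta$ vanishes to order $K$ at every point of $D\cap\eta^{-1}(z)$. A target $\psi$ on $U$ is \emph{complex identified} if it extends to a holomorphic function on $D$ that is composite to every order.
\end{Definition}

Order one says that complex parameter values with the same distribution give the same value of $\psi$. Order two adds the classical estimability condition, that the gradient of $\psi$ lies in the row space of the Jacobian of $\eta$, with the same coefficients along the fiber. Any holomorphic $G$ satisfying \eqref{eq:comp} on $U$ makes $\psi$ complex identified. Theorem~\ref{thm:main} shows that, for algebraic targets, the notion does not depend on the choice of $\overline\M$.

\section{Estimation under Complex Identification}\label{sec:pos}

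The argument leading to \eqref{eq:comp} shows that complex identification is necessary for unbiasedness. Our main result is that no other obstruction exists.

\begin{Theorem}\label{thm:main}
Under Assumptions~\ref{as:amb} and~\ref{as:alg} in Section~\ref{sec:cond}, the following are equivalent.
\begin{enumerate}
\item The target $\psi$ is complex identified.
\item For some $n$, there is an estimator that is integrable under every $P_y$ and unbiased for $\psi$ on $\Theta$.
\item There is a moderate sequence $(\delta_n)_{n\ge n^*}$ of estimators with finite variance that are exactly unbiased for $\psi$ on all of $U$, and that is efficient at every $\theta\in U$ outside the zero set of a nonzero polynomial.
\end{enumerate}
If, in addition, every coordinate of $\theta$ is complex identified, then the sequence can be chosen efficient at every $\theta\in U$.
\end{Theorem}

The difficulty is to pass from the first statement to the others. It is not enough to find some holomorphic $G$ satisfying \eqref{eq:comp}, because a holomorphic function need not be an expectation. Its growth has to be controlled. Define
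\[
w(y)=(1+|y|^2)\max\{1,\ 1/\dist(y,\C^d\setminus Y)\}.
\]
A holomorphic function on $Y$ is \emph{tempered} if it is bounded by $Cw^N$ for some $C$ and $N$. A holomorphic function on $D$ is tempered if it is bounded by $C(w\circ\eta)^N$. Tempered functions on $Y$ have unbiased estimators (Lemma~\ref{lem:amb}), and algebraic holomorphic functions on $D$ are tempered. The following theorem links these two facts.

\begin{Theorem}\label{thm:comp}
Under Assumptions~\ref{as:amb} and~\ref{as:alg}, there is an integer $K^*$, depending only on the model, such that every tempered function on $D$ that is composite to order $K^*$ equals $G\circ\eta$ for a tempered function $G$ on $Y$.
\end{Theorem}

In particular, only finitely many orders need to be checked, and the same number serves for all targets. When the whole parameter is of interest and $\eta$ is polynomial, first derivatives suffice and the space $\overline\M$ is not needed.

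\begin{Corollary}\label{cor:emb}
Under Assumptions~\ref{as:amb} and~\ref{as:alg}, suppose that $\eta$ is polynomial. The vector $\theta$ has an unbiased estimator for some $n$, integrable under every $P_y$, if and only if $\eta:D_0\to Y$ is injective and proper and its Jacobian has rank $p$ everywhere. In that case $\theta$ has estimators that are exactly unbiased for all large $n$ and efficient at every $\theta\in U$.
\end{Corollary}

Injectivity and full rank are the conditions that Zhang et al.\ (2022) impose on the binding function to obtain consistency and asymptotic normality. Corollary~\ref{cor:emb} says that exact unbiasedness requires the same conditions on $\eta$ over the complex numbers, together with properness.

\begin{Remark}
The exceptional set in Theorem~\ref{thm:main} cannot be removed. Take $X\sim\mathcal N(\mu(\theta),I_2)$ with $\mu(\theta)=(\theta^2-1,\theta^3-\theta)$, $U=(0,\infty)$ and $\psi=\theta^2-1$. This model is regular and $\psi$ has an unbiased estimator. Since $\mu(1)=\mu(-1)=0$, differentiating \eqref{eq:comp} at $\theta=\pm1$ forces $\partial G/\partial\mu=(1,0)$ at the origin. By the Cram\'er--Rao inequality in the ambient family, every unbiased estimator as in the theorem has variance at least $1/n$ at $\theta=1$. The bound in the model is $1/(2n)$.
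\end{Remark}

\section{Estimation without Complex Identification}\label{sec:neg}

For a moderate sequence, the expectations $G_n(y)=\E_y(\delta_n)$ are at most exponentially large on compact subsets of $Y$. If $G_n\circ\eta$ approaches $\psi$ on $\Theta$ faster than exponentially, this bound is strong enough to carry the convergence to all of $D$. The limit then inherits the relations satisfied by each $G_n\circ\eta$. This gives the first part of the next result.

\begin{Theorem}\label{thm:exp}
Suppose that Assumptions~\ref{as:amb} and~\ref{as:alg} hold.
\begin{enumerate}
\item If $\psi$ is not complex identified, then for every moderate sequence there is $C<\infty$ such that $B_n\ge e^{-Cn}$ for all large $n$.
\item Under Assumption~\ref{as:reg} in Section~\ref{sec:cond}, there are $c>0$ and a moderate sequence, efficient at every $\theta\in\Theta$, such that $B_n\le e^{-cn}$ for all large $n$.
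\end{enumerate}
\end{Theorem}

The lower bound holds for every choice of $\Theta$, however small and however far from the point where identification fails. Combining the first part with Theorem~\ref{thm:main} gives the gap announced in the introduction.

\begin{Corollary}
Under Assumptions~\ref{as:amb} and~\ref{as:alg}, if some moderate sequence satisfies $\liminf_n B_n^{1/n}=0$, then $\psi$ has an exactly unbiased estimator for all large $n$.
\end{Corollary}

Consequently, no general-purpose correction can deliver zero bias under smoothness conditions alone. A structural hypothesis, such as the affine bias assumed by Zhang et al.\ (2022), is unavoidable, and complex identification is the weakest possible one.

\section{Applications}\label{sec:app}

\subsection{The Three Scalar Models}\label{sec:scalar}

We return to Section~\ref{sec:motiv}, with $U=(0,\infty)$. In the first model $D_0=\C$, which contains the critical points $\pm i/\sqrt3$. In the second, $\re\{1+\pi(\theta)\}>0$ on $[0,\infty)$ and on the whole imaginary axis, so $D_0$ again contains them. In both cases $\theta$ is not composite to order two, and Theorem~\ref{thm:exp} applies. In the third model, the critical values $\pm2i/(3\sqrt3)$ lie on the boundary of the right half-plane. Hence $\pi$ is an unramified covering of this simply connected set and maps $D_0$ biholomorphically onto it. Corollary~\ref{cor:emb} applies.

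\subsection{Causal Effects in Two Path Models}

Consider linear structural equations with centered Gaussian errors $\varepsilon_j$ and $\omega_{jk}=\cov(\varepsilon_j,\varepsilon_k)$. Covariances are extended bilinearly to complex parameters. Principal submatrices of $\Sigma$ are nonsingular on $Y$, so regression coefficients are holomorphic there.

The first model is the napkin graph of Pearl and Mackenzie (2018):
\[
V_1=\varepsilon_1,\quad V_2=\lambda_{21}V_1+\varepsilon_2,\quad V_3=\lambda_{32}V_2+\varepsilon_3,\quad V_4=\gamma V_3+\varepsilon_4,
\]
where the only correlated errors are those with indices $(1,3)$ and $(1,4)$. Let $b_j$ be the coefficient of $V_2$ in the regression of $V_j$ on $(V_1,V_2)$. Then $b_3=\lambda_{32}$ and $b_4=\gamma b_3$. The instrumental variable formula $\gamma=b_4/b_3$ has poles, but the equation $\cov(\varepsilon_3,\varepsilon_4)=0$ gives
\[
\gamma=(\Sigma_{34}-b_3\Sigma_{24}+b_4\Sigma_{23})/\Sigma_{33},
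\]
which is holomorphic on $Y$. Thus $\gamma$ has exactly unbiased estimators, even if the instrument is arbitrarily weak.

The second model has the same first three equations, followed by
\[
V_4=\lambda_{42}V_2+\lambda_{43}V_3+\varepsilon_4,\qquad V_5=\gamma V_4+\varepsilon_5,
\]
and now the correlated errors are those with indices $(1,4)$, $(1,5)$ and $(3,5)$. All the $\lambda_{jk}$ are regression coefficients. The effect $\gamma$ solves $\cov(V_5-\gamma V_4,\varepsilon_j)=0$ for $j=2,4$. With $\tau=\lambda_{42}+\lambda_{43}\lambda_{32}$,
\[
\cov(V_4,\varepsilon_2)=\tau\omega_{22},\qquad \cov(V_4,\varepsilon_4)=\omega_{44}+\tau\lambda_{21}\omega_{14}.
\]
These never vanish together at real parameters. The model is therefore globally identified in the sense of Drton et al.\ (2011), with a smooth inverse, and it has no real singular point.

Nevertheless $\gamma$ is not complex identified. For $s\in[0,1]$, take
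\begin{gather*}
\lambda_{21}=\lambda_{43}=1,\quad \lambda_{32}=-\lambda_{42}=is,\quad \gamma=\omega_{15}=\omega_{35}=0,\quad \omega_{14}=2is,\\
(\omega_{11},\dots,\omega_{55})=(1,\ 1,\ 1+2s^2,\ 2-2s^2,\ 1).
\end{gather*}
Then $V_5$ is uncorrelated with the other variables, and $(V_1,V_2,V_3,V_4-V_3)$ has covariance matrix
\[
\begin{pmatrix}1&1&is&is\\ 1&2&2is&0\\ is&2is&1&0\\ is&0&0&2\end{pmatrix},
\]
whose real part is positive definite. The path starts in $U$, so it stays in $D_0$. At $s=1$ we have $\tau=\omega_{44}=0$. We can then replace $\gamma$ by any $g\in\C$ and $\varepsilon_5$ by $V_5-gV_4$ without changing $\Sigma$ or violating a zero constraint. So $\gamma$ is not composite to order one. It has no unbiased estimator at any sample size, and its optimal bias is exponential in $n$.

\subsection{Logistic Regression with Misclassified Responses}

The method behind the lower bound also covers some targets that are not algebraic. Here is the case of the model used in the data analysis of Zhang et al.\ (2022), which includes ordinary logistic regression.

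\begin{Proposition}\label{prop:logit}
Let $n$ independent binary responses have success probabilities $(1-a)/\{1+\exp(-x_i\T\beta)\}$, where $a\in[0,1)$ is known and the $x_i$ belong to a fixed finite subset of $\mathbb Z^p$. Let $\Theta\subset\R^p$ be compact with nonempty interior. For every sequence of estimators of $\beta_j$ with $|\delta_n|\le C_0^n$, there is $C<\infty$ such that the maximal bias over $\Theta$ is at least $e^{-Cn}$ for all large $n$.
\end{Proposition}

\section{Conclusions}\label{sec:concl}

In algebraic models, bias correction ends in one of two ways. A complex identified target can be estimated with no bias at a finite sample size, and generically with no loss of efficiency. For any other target the best possible bias is exponentially small, and this is attained by an efficient estimator when the model is regular.

The results concern a fixed dimension and independent replicates. We have not determined the smallest $n^*$ or the best constant in the exponent. The unbiased estimators are constructed to establish existence: they are not instances of JINI, and they may take values outside the range of $\psi$. It would be useful to compute them by simulation, and to find a graphical criterion for complex identification in path models.

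\section{Technical Conditions}\label{sec:cond}

\begin{Assumption}\label{as:amb}
Under $P_y$, an observation consists of three independent parts, any of which may be absent: a vector with law $\mathcal N_q(\mu,\Sigma)$, a categorical variable, and a vector of independent Poisson counts. The vector $y$ lists $\mu$, the distinct entries of $\Sigma$, all cell probabilities but one, and the Poisson means. The set $Y_0$ consists of all values with $\Sigma$ positive definite and with all cell probabilities and Poisson means positive.
\end{Assumption}

Known means or covariances are obtained as submodels. Several categorical variables are merged into one. A fixed design that is replicated $n$ times is covered by stacking one replicate into a single observation.

Our estimators are required to be integrable under the ambient family. This is automatic for categorical data. For Gaussian data it follows from integrability under the model whenever the model is closed under rescaling of $\Sigma$, since a Gaussian density is dominated by a multiple of any Gaussian density with larger covariance. The requirement does exclude estimators that rely on a known sign restriction, such as that of Andrews and Armstrong (2017). Some bound on the size of the estimators is also needed in Theorem~\ref{thm:exp}. Without it, polynomial approximation makes the bias in a Gaussian model arbitrarily small at a fixed $n$.

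\begin{Assumption}\label{as:alg}
The map $\eta:U\to Y_0$ is rational, with real coefficients and with denominators that do not vanish on $U$. The function $\psi:U\to\R$ is real analytic, and $Q(\theta,\psi(\theta))=0$ on $U$ for some nonzero polynomial $Q$.
\end{Assumption}

Models of this kind are surveyed by Drton and Sullivant (2007). Logistic and log-linear models with integer covariates are rational in the odds ratios and rate ratios. Algebraic targets include all rational functions, as well as standard deviations and correlations. The gap can fail for other targets. For Bernoulli data with mean $\theta$, the function $e^\theta$ has no unbiased estimator, but unbiased estimation of its Taylor polynomial of degree $n$ gives a bounded estimator with bias at most $e/(n+1)!$.

\begin{Assumption}\label{as:reg}
The map $\eta$ is injective on $U$, and its Jacobian has rank $p$ on $U$.
\end{Assumption}

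This is the usual regularity condition at real parameter values. It is used only for the upper bound in Theorem~\ref{thm:exp}.

\newpage
\appendix
\centerline{\Large\sc Supplementary Materials}

\section{Two preliminary lemmas}

Constants $C,c$ and exponents $N$ may change from line to line, and may depend on the function that is being extended. Exponents denoted by $A,A_0,A_1,A_2$ do not depend on that function. The weight $w$ is semialgebraic and has compact sublevel sets in $Y$. Since $Y$ is convex, $\log w$ is plurisubharmonic. The ball of radius $1/\{2w(y)\}$ about $y$ lies in $Y$, and $w$ varies on it by a bounded factor. By Cauchy's estimates, derivatives of tempered functions are tempered.

We use standard facts from Bochnak et al.\ (1998, Chapter~2). Semialgebraic sets are stable under projection and closure, and they have finitely many connected components, each semialgebraic. A semialgebraic function of one real variable grows at most polynomially.

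\begin{Lemma}\label{lem:growth}
Let $f$ and $W\ge1$ be semialgebraic functions on a semialgebraic set. If $f$ is bounded on each set $\{W\le\tau\}$, then $|f|\le CW^N$ for some $C$ and $N$.
\end{Lemma}

\begin{proof}
The function $\tau\mapsto\sup\{|f|:W\le\tau\}$ is finite and semialgebraic for large $\tau$.
\end{proof}

For the next lemma, write $y=(y',y'')$ with $y''\in\C^e$. Let $t=(t_1,\dots,t_e)$ and $b\ne0$ be polynomials such that $\det(\partial t/\partial y'')$ divides $b$, and put
\[
T^\circ=\{t=0,\ b\neq0\},\qquad W=w\,(1+1/|b|).
\]
Note that $|b|W\le Cw^A$. Near a point of $T^\circ$, the functions $(y',t)$ are local coordinates, and we regard a function on $T^\circ$ as a local function of $y'$.

\begin{Lemma}\label{lem:dbar}
For each $K$ there is an integer $L\ge0$, depending only on $b,t,K$, with the following property. Let $a_\alpha$, $|\alpha|<K$, be holomorphic on $T^\circ\cap Y$ and bounded by $Cw^N$ for some $N$. Then there is a tempered $H$ on $Y$ such that $H-b^L\sum_\alpha a_\alpha(y')t^\alpha$ vanishes to order $K$ at every point of $T^\circ\cap Y$.
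\end{Lemma}

\begin{proof}
If $e=0$, take $L=0$ and apply Riemann's extension theorem. Let $e\ge1$ and $\Omega=Y\setminus\{b=0\}$, which is pseudoconvex.

For $y\in\Omega$, a ball of radius $cW(y)^{-A}$ about $y$ lies in $\Omega$, and $w$ and $W$ vary on it by bounded factors. The first two derivatives of $t$, the inverse of $\partial t/\partial y''$ and the almost everywhere gradient of $W$ are all $O(W^A)$. The quantitative inverse function theorem therefore gives $\epsilon>0$, an exponent $A_0$ and a radius $\varrho(y)=cW(y)^{-A}$, no larger than the previous one, with the following property. For $y$ in the open set $O=\{y\in\Omega:|t|W^{A_0}<\epsilon\}$, the equation $t(y',u)=0$ has exactly one solution with $|u-y''|<\varrho(y)$, and this solution satisfies $|u-y''|<\varrho(y)/2$. By uniqueness, $\sigma(y)=(y',u)$ is a holomorphic retraction of $O$ onto $T^\circ\cap Y$, and $w\circ\sigma\le Cw$.

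Put $F=\sum_\alpha(a_\alpha\circ\sigma)t^\alpha$ on $O$. Let $\chi=\kappa(|t|W^{A_0}/\epsilon)$, where $\kappa$ is Lipschitz, equal to one on $[0,1/3]$ and zero on $[2/3,\infty)$. The form $f=\bar\partial(\chi F)=F\bar\partial\chi$ is $\bar\partial$-closed on $\Omega$ and vanishes where $|t|<\epsilon W^{-A_0}/3$. Hence
\[
|f|\,|t|^{-(e+K)}\le Cw^NW^L,
\]
with $L$ independent of $N$. The function
\[
\varphi=2(e+K)\log|t|+2N_1\log w-2L\log|b|
\]
is plurisubharmonic on $\Omega$, and $\int|f|^2e^{-\varphi}<\infty$ when $N_1$ is large.

We now use H\"ormander (1990, Theorem~4.4.2). On a pseudoconvex open set, for any plurisubharmonic $\varphi$ and any $\bar\partial$-closed $(0,1)$-form $f$ with $\int|f|^2e^{-\varphi}<\infty$, there is $g$ with $\bar\partial g=f$ and $\int|g|^2e^{-\varphi}(1+|y|^2)^{-2}<\infty$. The function $H=b^L(\chi F-g)$ is then holomorphic on $\Omega$, and $\int|H|^2w^{-N_2}<\infty$ for some $N_2$. Being locally square integrable, it extends holomorphically across $\{b=0\}$. By the mean value inequality it is tempered. Near $T^\circ\cap Y$ we have $\chi=1$, the function $g$ is holomorphic, and $|g|^2|t|^{-2(e+K)}$ is locally integrable. So the Taylor coefficients of $g$ in $t$ of degree at most $K$ vanish.
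\end{proof}

\section{Proof of Theorem~\ref{thm:comp}}

We prove the following statement for every algebraic set $T\subset\C^d$.

\medskip\noindent
\emph{For each $K\ge1$ there is $K^*(T,K)$ such that, for every tempered $\psi$ on $D$ that is composite to order $K^*(T,K)$, there is a tempered $G$ on $Y$ for which $\psi-G\circ\eta$ vanishes to order $K$ at every point of $D\cap\eta^{-1}(T)$.}
\medskip

The theorem is the case $T=\C^d$, $K=1$. The statement is trivial for empty $T$. By Noetherian induction, we may assume that $T$ is nonempty and that the statement holds, for all orders, for every proper algebraic subset of $T$. Fix $K$. The choices in Steps~1 and~2 do not involve $\psi$. On $\M$ we write $y',t,b,w$ for their compositions with $\eta$.

\paragraph{Step 1: a generic piece of $T$.}
Take a smooth point of $T$, and polynomials $t_1,\dots,t_e$ with independent differentials that define $T$ near this point. After permuting coordinates, we can choose $b$, divisible by $\det(\partial t/\partial y'')$, such that
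\[
T\setminus\{b=0\}=\{t=0,\ b\ne0\}=T^\circ
\]
is nonempty and irreducible. We may multiply $b$ by any polynomial that does not vanish identically on $T^\circ$. We call this shrinking, and we do it finitely many times.

After shrinking, $\eta^{-1}(T^\circ)$ is a finite disjoint union of smooth locally closed subvarieties $F_j$ with two properties. First, $\eta:F_j\to T^\circ$ is a submersion. Second, there are regular functions $u$ on a Zariski neighborhood of $F_j$ such that $(y',u)$ are local coordinates at each of its points. To see this, take an irreducible component of the part not yet covered. If it does not dominate $T^\circ$, remove it by shrinking. Otherwise, generic smoothness gives a dense open subset on which $\eta$ is a submersion to $T^\circ$. There the functions $y'$ have independent differentials, so they can be completed to local coordinates on a smaller open subset, which we take as $F_j$. The process ends by Noetherianity.

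Let $\Lambda$ be the variety of triples $\lambda=(j,x,\beta)$ with $x\in F_j$ and $|\beta|<K$. It maps submersively to $T^\circ$ by $\lambda\mapsto\eta(x)$. Each $\lambda$ defines a functional $\lambda(f)=\partial_u^\beta f(x)$, which differentiates with $y'$ held fixed. The functions $\ell_\alpha(\lambda)=\lambda(t^\alpha)$, $|\alpha|<K$, are regular on $\Lambda$. Let $\Lambda^D$ be the subset where $x\in D$. It is open and closed in the part of $\Lambda$ above $Y$.

For a set $J$ of multi-indices of length less than $K$, let $\Phi_J$ be the variety of tuples $(\lambda_1,\dots,\lambda_{|J|})$ that lie above a common point of $T^\circ$ and satisfy $\det\{\ell_\alpha(\lambda_k)\}_{\alpha\in J,\,k\le|J|}\ne0$. For $J=\emptyset$ take $\Phi_J=T^\circ$. A morphism from a complex algebraic variety to an irreducible one is a topologically locally trivial fibration, possibly with empty fiber, over a dense Zariski open set (Verdier, 1976, Corollary~5.1). After shrinking, each $\Phi_J\to T^\circ$ is therefore such a fibration.

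Let $\Phi_J^D$ consist of the tuples above $Y$ with all entries in $\Lambda^D$, and let $T_J$ be its image in $T^\circ\cap Y$. The set $\Phi_J^D$ is open and closed in the part of $\Phi_J$ above $Y$. By local triviality, $T_J$ is open and closed in $T^\circ\cap Y$. On each connected component $\Gamma$ of $T^\circ\cap Y$, choose $J$ of maximal size with $\Gamma\subset T_J$. Then, at every $z\in\Gamma$:
\begin{equation}\label{eq:rank}
\text{the columns $\alpha\in J$ are a basis of the column space of }\{\ell_\alpha(\lambda)\}_{\lambda\in\Lambda^D\text{ above }z}.
\end{equation}
Indeed these columns are independent, and a larger rank at $z$ would give $z\in T_{J'}$, hence $\Gamma\subset T_{J'}$, for a larger $J'$.

The polynomial $b$ is now fixed. Let $L$ be given by Lemma~\ref{lem:dbar}, and put $T'=T\cap\{b=0\}$ and $Z=\eta^{-1}(T')$.

\paragraph{Step 2: three estimates.}
Embed $\overline\M$ as a real algebraic submanifold of a Euclidean space, which gives a semialgebraic distance. Cover it by finitely many semialgebraic holomorphic charts, each extending to a neighborhood of its closure. Let $|f|_x$ be the largest modulus of a derivative of $f$ of order less than $K$ at $x$, in the charts that contain $x$. For $x\in D$ put
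\[
r(x)=\min\{1,\dist(x,\overline\M\setminus D)\},\qquad \Delta(x)=\min\{1,\dist(x,Z)\}.
\]
Since $\eta:D\to Y$ is proper, Lemma~\ref{lem:growth} bounds each of $w$ and $1/r$ by a constant times a power of the other. By Cauchy's estimates, every derivative of a tempered function on $D$ is $O(r^{-N})$.

Suppose that $\rho$ is tempered on $D$ and vanishes to order $K'\ge K$ on $D\cap Z$. Then
\begin{equation}\label{eq:taylor}
|\rho|_x\le Cw(x)^N\Delta(x)^{K'-K}.
\end{equation}
If $\Delta(x)\le cr(x)$, with $c$ small, this is Taylor's theorem at a point of $Z$ within distance $2\Delta(x)$ of $x$. Such a point lies in $D$. If $\Delta(x)>cr(x)$, the bound follows by increasing $N$.

Next, the sets $\{w+1/\Delta\le\tau\}$ in $D\cap\eta^{-1}(T^\circ)$ are compact, so $1/|b|$ is bounded on them. Lemma~\ref{lem:growth} gives an integer $A_1\ge1$ such that
\begin{equation}\label{eq:loj}
\Delta^{A_1}\le Cw^{A_1}|b|\qquad\text{on }D\cap\eta^{-1}(T^\circ).
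\end{equation}

Finally, for $z\in\Gamma$ and $\rho$ holomorphic on $D$, consider the linear system
\begin{equation}\label{eq:sys}
\sum_{|\alpha|<K}\ell_\alpha(\lambda)\,a_\alpha=\lambda\big(\rho/b^{L+K}\big)\qquad\text{for all }\lambda\in\Lambda^D\text{ above }z.
\end{equation}
Suppose that it is solvable at every $z\in\Gamma$. By \eqref{eq:rank}, it has a unique solution $a(z)$ with $a_\alpha=0$ for $\alpha\notin J$. This solution is given by Cramer's rule applied to any tuple in $\Phi_J^D$ above $z$. As $\Phi_J^D\to T^\circ$ is a submersion, it has local holomorphic sections, so $a$ is holomorphic on $\Gamma$.

For a given tuple, Cramer's rule is a linear map from the jets of $\rho$ at the points of the tuple to $a(z)$. Its operator norm is a semialgebraic and locally bounded function of the tuple, and it does not depend on $\rho$. The infimum of this norm over the tuples above $z$ is semialgebraic in $z$, and it is locally bounded because of the local sections. The sublevel sets of $W$ in $\Gamma$ are compact, and there are finitely many components $\Gamma$. So Lemma~\ref{lem:growth} gives an integer $A_2\ge0$, independent of $\rho$, such that
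\begin{equation}\label{eq:cramer}
|a(z)|\le CW(z)^{A_2}\sup\{|\rho|_x:x\in D,\ \eta(x)=z\}.
\end{equation}
If the fiber is empty, then $a(z)=0$.

\paragraph{Step 3: the correction.}
Put $K'=K+A_1A_2$ and $K^*(T,K)=\max\{K,K^*(T',K')\}$. Let $\psi$ be tempered and composite to this order. By induction there is a tempered $G_1$ such that $\rho=\psi-G_1\circ\eta$ vanishes to order $K'$ on $D\cap Z$.

The system \eqref{eq:sys} is solvable at every $z\in T^\circ\cap Y$. Indeed, let $P$ be a polynomial that witnesses compositeness to order $K$ at $z$, and put $h=(P-G_1)/b^{L+K}$. Then $\rho/b^{L+K}-h\circ\eta$ vanishes to order $K$ on $D\cap\eta^{-1}(z)$. The Taylor coefficients of $h$ in $t$, with $y'$ fixed at $z'$, therefore solve the system.

Combining \eqref{eq:taylor}, \eqref{eq:loj} and \eqref{eq:cramer}, we obtain
\[
|a|\le Cw^NW^{A_2}|b|^{A_2}\le Cw^{N'}\qquad\text{on }T^\circ\cap Y.
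\]
Let $H$ be the tempered function that Lemma~\ref{lem:dbar} associates with $a$, and put $G=G_1+b^KH$. On $D\cap Z$, both $\rho$ and $b^K\,H\circ\eta$ vanish to order $K$, and so does $\psi-G\circ\eta$.

It remains to consider $x\in D\cap F_j$. Near $x$, put
\[
f=\rho/b^{L+K}-\sum_\alpha a_\alpha(y')t^\alpha.
\]
By \eqref{eq:sys}, at every nearby point of $F_j$, all derivatives of $f$ of order less than $K$ taken with $y'$ fixed vanish. Since $y'$ is a submersion on $F_j$, there are local coordinates $(y',v_1,v_2)$ in which $F_j=\{v_2=0\}$. Then $\partial_{v_2}^\beta f=0$ on $F_j$ for $|\beta|<K$, so $f$ vanishes to order $K$ at $x$. By the choice of $H$, the function $\psi-G\circ\eta$ differs from $b^{L+K}f$ by a function that vanishes to order $K$ at $x$. This completes the induction. \qed

\section{Estimation in the ambient family}

Let $\xi(X)\in\R^d$ be the natural sufficient statistic, made of the Gaussian coordinates and their products, the indicators of all cells but one, and the counts. Its mean $m(y)=\E_y\{\xi(X)\}$ is a polynomial automorphism of $\C^d$, and its sample average $\bar\xi_n$ is complete and sufficient. Primes denote Jacobians from now on. Put
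\[
\zeta_y=m'(y)^{-1}\{\xi(X)-m(y)\},\qquad V(y)=\cov_y(\zeta_y),
\]
and let $\bar\zeta_y$ be the sample average of $\zeta_y$. The ambient score is $V^{-1}\zeta_y$. Hence, at $y=\eta(\theta)$,
\begin{equation}\label{eq:score}
\bar\ell_n=(\eta')\T V^{-1}\bar\zeta_y,\qquad I=(\eta')\T V^{-1}\eta'.
\end{equation}
The last two parts of the next lemma are versions of the classical results of Washio et al.\ (1956) and Portnoy (1977), with the uniformity that we need.

\begin{Lemma}\label{lem:amb}
\begin{enumerate}
\item For each compact $\K\subset Y$ there are $y\in Y_0$ and $C$ such that $|p_z|\le Cp_y$ for all $z\in\K$. If $\delta$ is integrable under every $P_y^{\otimes n}$, then $z\mapsto\int\delta\,p_z^{\otimes n}$ is holomorphic on $Y$ and bounded on $\K$ by $C^n\E_y|\delta|$.
\item For each $N$ there is a sample size at which every holomorphic $G$ with $|G|\le w^N$ has an unbiased estimator on $Y_0$. Its second moment is bounded on compact subsets of $Y_0$, uniformly in $G$.
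\item Let $G$ be tempered and real on $Y_0$. For large $n$ it has a unique unbiased estimator $\delta_n[G]$ that is a function of $\bar\xi_n$. Uniformly on compact subsets of $Y_0$,
\[
\E_y\big\{\delta_n[G]-G(y)-G'(y)\bar\zeta_y\big\}^2=O(n^{-2}).
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
\emph{Part 1.} Inversion maps the set $\{\re\Sigma\succ0\}$ onto itself. On $\K$, the Gaussian factor of $p_z$ is therefore bounded by $Ce^{-c|x|^2}$. Take $y$ with a large covariance, uniform cell probabilities and large Poisson means. Holomorphy follows by dominated convergence.

\emph{Part 2.} By Cauchy's estimates, $G$ is a polynomial of degree at most $2N$ in the coordinates other than $\Sigma$, with coefficients that are tempered in $\Sigma$ uniformly in $G$. Each of those coordinates has an unbiased estimator from one observation. Products are estimated from disjoint blocks of observations. So we may assume that $G$ depends on $\Sigma$ only.

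Let $S$ be the centered sum of squares matrix of $\nu+1$ observations, with $\nu$ even. With $\Xi=\Sigma^{-1}$, it has density
\[
c_\nu(\det\Xi)^{\nu/2}(\det S)^{(\nu-q-1)/2}e^{-\tr(\Xi S)/2},\qquad S\succ0.
\]
Put $F(\Xi)=G(\Xi^{-1})(\det\Xi)^{-\nu/2}$. For real $\Xi\succ0$ and real symmetric $S$, define
\[
f(S)=c_q\int F(\Xi+iR)\,e^{\tr\{(\Xi+iR)S\}/2}\,dR,
\]
where $R$ ranges over real symmetric matrices and $c_q$ is the constant of Fourier inversion. By Lemma~\ref{lem:growth}, $|G\{(\Xi+iR)^{-1}\}|\le C(1+|\Xi|+|\Xi^{-1}|+|R|)^{N'}$, where $C$ and $N'$ depend only on $N$. Substitute $R=\Xi^{1/2}\tilde R\,\Xi^{1/2}$, which has Jacobian $(\det\Xi)^{(q+1)/2}$, and note that $|\det(\Xi+iR)|\ge(1+|\tilde R|^2)^{1/2}\det\Xi$. For large $\nu$ the integral converges absolutely, does not depend on $\Xi$ by Cauchy's theorem, and satisfies
\[
|f(S)|\le C(\det\Xi)^{-(\nu-q-1)/2}(1+|\Xi|+|\Xi^{-1}|)^{N'}e^{\tr(\Xi S)/2}.
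\]
If $v\T Sv<0$ for some $v$, take $\Xi=I_q+\tau vv\T$ and let $\tau\to\infty$ to get $f(S)=0$. If $S\succ0$, take $\Xi=S^{-1}$. This shows that $\delta=f(S)/\{c_\nu(\det S)^{(\nu-q-1)/2}\}$ satisfies
\[
|\delta|\le C(1+|S|+|S^{-1}|)^{N'}.
\]
Since $N'$ does not depend on $\nu$, the second moment of $\delta$ is locally bounded once $\nu$ is large. Fourier inversion gives $\int f(S)e^{-\tr(\Xi S)/2}dS=F(\Xi)$, which says that $\E(\delta)=G(\Sigma)$.

\emph{Part 3.} Fix $a$ in a compact subset of $Y_0$. As $Y$ is convex, Taylor's formula gives
\[
G(y)=G(a)+G'(a)(y-a)+\sum_{j,k}(y_j-a_j)(y_k-a_k)G_{jk}(y)
\]
on $Y$. The $G_{jk}$ are tempered uniformly in $a$, because $w\le Cw(y)$ on the segment from $a$ to $y$.

Each $y_j$ is a polynomial in $m(y)$. It is therefore estimated without bias by a polynomial in independent copies of $\xi(X)$, and the U-statistic of this kernel has linear Hoeffding term $(\bar\zeta_a)_j$ at $y=a$. Estimate each remainder term by a product over three disjoint blocks, using Part~2 for $G_{jk}$ and taking real parts. At $y=a$ the first two factors have mean zero, so the product has zero conditional mean given any one observation. The U-statistic $U_n$ of the whole kernel is thus unbiased for $G$ on $Y_0$, and Hoeffding's decomposition gives
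\[
\E_a\big\{U_n-G(a)-G'(a)\bar\zeta_a\big\}^2=O(n^{-2})
\]
uniformly in $a$. By completeness, $\E(U_n\mid\bar\xi_n)$ is the unique unbiased function of $\bar\xi_n$, so it does not depend on $a$. Since $\bar\zeta_a$ is a function of $\bar\xi_n$, Jensen's inequality concludes the proof.
\end{proof}

\section{Proofs of Theorem~\ref{thm:exp} and Proposition~\ref{prop:logit}}

\begin{Lemma}\label{lem:prop}
Let $\Omega\subset\C^p$ be open and connected, and let $E\subset\Omega$ be a real cube with nonempty interior in $\R^p$. Let $f_n$ be holomorphic on $\Omega$, with $|f_n|\le C_\K^n$ on each compact $\K\subset\Omega$. If $\sup_E|f_n|^{1/n}\to0$ along a subsequence, then $\sup_\K|f_n|^{1/n}\to0$ along that subsequence for every compact $\K\subset\Omega$.
\end{Lemma}

\begin{proof}
Apply the two-constants theorem on a disc slit along a real interval, one variable at a time. This bounds $|f_n|$ on a small complex ball about the center of $E$ by $(\sup_E|f_n|)^\gamma C^n$, with $\gamma>0$ independent of $n$. The three circles theorem, applied on complex lines along finitely many chains of balls, gives a bound of the same form on $\K$.
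\end{proof}

\paragraph{First part of Theorem~\ref{thm:exp}.}
Suppose that a moderate sequence satisfies $B_n^{1/n}\to0$ along a subsequence, to which we restrict attention. We show that $\psi$ is complex identified. By Lemma~\ref{lem:amb}, $G_n(z)=\int\delta_np_z^{\otimes n}$ is holomorphic on $Y$ and at most exponentially large on compact sets. Put $g_n=G_n\circ\eta$ on $D$.

The functions $Q(\theta,g_n(\theta))$ are at most exponentially large on compact subsets of $D_0$, and they are $O(B_n)$ on $\Theta$. By Lemma~\ref{lem:prop} they tend to zero locally uniformly on $D_0$. Hence $(g_n)$ is locally bounded on $D_0$ away from the zeros of the leading coefficient of $Q$ in its last argument. This set is the complement in $D$ of a proper analytic subset. By the maximum principle, $(g_n)$ is locally bounded on all of $D$. Since $g_n\to\psi$ on a real open set, Vitali's theorem shows that $g_n$ converges locally uniformly on $D$ to a holomorphic extension of $\psi$.

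Fix $z\in Y$ and $K$. To a holomorphic function on $D$, associate the family of its jets of order less than $K$ at the points of $D\cap\eta^{-1}(z)$. The families that come from $P\circ\eta$, with $P$ a polynomial of degree less than $K$, form a finite-dimensional space. This space is closed under pointwise limits. It contains the family of $g_n$, as we see by taking for $P$ the Taylor polynomial of $G_n$ at $z$. It therefore contains the family of $\psi$, and $\psi$ is composite to order $K$. \qed

\paragraph{Second part of Theorem~\ref{thm:exp}.}
By Assumption~\ref{as:reg} and the compactness of $\Theta$, the map $(\theta,v)\mapsto\eta(\theta)+v$, restricted to $v$ with $(\eta')\T V^{-1}v=0$, is an analytic diffeomorphism from a neighborhood of $\Theta\times\{0\}$ onto a neighborhood of $\eta(\Theta)$. Define $G(\eta(\theta)+v)=\psi(\theta)$ there. Then $G'=\psi'I^{-1}(\eta')\T V^{-1}$ on $\eta(\Theta)$, so by \eqref{eq:score} the term $G'\bar\zeta_y$ is the efficient linear term.

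The function $G\circ m^{-1}$ is holomorphic near the real compact set $m\{\eta(\Theta)\}$, and such a set has a basis of polynomially convex compact neighborhoods. A function that is holomorphic near a polynomially convex compact set is approximated on it at a geometric rate by polynomials (Siciak, 1962). So there are real polynomials $P_k$ of degree at most $k$ with $|P_k-G\circ m^{-1}|\le Ce^{-ck}$ on all polydiscs of some fixed radius $\varrho$ centered in $m\{\eta(\Theta)\}$.

Let $k=\lfloor\epsilon n\rfloor$, and let $\delta_n$ be obtained from $P_k$ by replacing each monomial with the U-statistic of the corresponding product of coordinates of $\xi$ at distinct observations. Then $\E_y(\delta_n)=P_k\{m(y)\}$, so the bias is exponentially small. The coefficients of $P_k$ are at most $C^k$ by Cauchy's estimates, so the sequence is moderate.

For $y\in\eta(\Theta)$, the Hoeffding term of order $j$ of $\delta_n$ is the U-statistic of the degree $j$ part of the Taylor expansion of $P_k$ at $m(y)$, evaluated at the centered variables $\xi(X_l)-m(y)$. The moduli of the coefficients of that part sum to at most $C(d/\varrho)^j$. Let $\sigma^2$ bound the variances of the coordinates of $\xi$ on $\eta(\Theta)$. Using $\binom nj\ge(n/j)^j$, the terms with $j\ge2$ have total variance at most
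\[
C\sum_{j=2}^k\Big(\frac{d^2\sigma^2j}{\varrho^2n}\Big)^j=O(n^{-2}),
\]
provided that $\epsilon d^2\sigma^2/\varrho^2\le1/2$. The gradients of $P_k$ converge to that of $G\circ m^{-1}$, so the sequence is efficient on $\Theta$. \qed

\paragraph{Proposition~\ref{prop:logit}.}
The function $g_n(\beta)=\E_\beta(\delta_n)$ is holomorphic on the complement in $\C^p$ of the zeros of the finitely many functions $1+\exp(-x\T\beta)$. This set is connected, and $g_n$ is at most exponentially large on its compact subsets. Moreover, $g_n$ is unchanged when $2\pi i$ is added to $\beta_j$. If the claim failed, Lemma~\ref{lem:prop} would give $g_n(\beta)\to\beta_j$ on this set along a subsequence, which contradicts the periodicity. \qed

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:emb}}

\paragraph{Theorem~\ref{thm:main}.}
The third statement implies the second. If the second holds, use the same estimator at all larger sample sizes. This is a moderate sequence with $B_n=0$, so the first statement follows from Theorem~\ref{thm:exp}.

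Assume the first statement. We may take $Q$ irreducible. Remove from $D_0$ the zeros of the leading coefficient and of the discriminant of $Q$ in its last argument. Over the remaining connected set, $\{Q=0\}$ is a finite covering, and the graph of $\psi$ is one of its connected components. That graph is semialgebraic, and so is its closure in $D\times\C$, which is the graph of $\psi$ over $D$. By Lemma~\ref{lem:growth}, $\psi$ is tempered. Theorem~\ref{thm:comp} gives a tempered $G$ with $\psi=G\circ\eta$. Replacing $G(y)$ by $\{G(y)+\overline{G(\bar y)}\}/2$ makes it real on $Y_0$ and preserves this identity on $U$.

Let $h$ be a finite vector of tempered functions that are real on $Y_0$ and vanish on $\eta(U)$. Call $\theta$ \emph{good} if the kernel of $h'\{\eta(\theta)\}$ equals the range of $\eta'(\theta)$. We construct a sequence that is efficient at every good point.

Let $(\K_k)$ be an increasing exhaustion of $Y_0$ by compact sets. The row vector
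\[
c_k=G'V(h')\T\big\{h'V(h')\T+k^{-1}\mathrm{Id}\big\}^{-1}
\]
is continuous on $Y_0$. Choose a row $\tilde c_k$ of real polynomials within $1/k$ of it on $\K_k$, and put $G_k=G-\tilde c_kh$. Each $G_k$ is tempered and satisfies $G_k\circ\eta=\psi$ on $U$. At $y=\eta(\theta)$ we have $h=0$, so $G_k'=G'-\tilde c_kh'$. This converges to the residual $g$ of $G'$ after projection on the rows of $h'$ in the inner product defined by $V$. Thus
\[
h'Vg\T=0,\qquad g\eta'=\psi'.
\]
If $\theta$ is good, then $Vg\T=\eta'v$ for some $v$. By \eqref{eq:score}, $Iv=\nabla\psi$ and $g\bar\zeta_y=v\T\bar\ell_n$.

Now let $k_n\to\infty$ so slowly that, for all $n\ge n^*$, the estimator $\delta_n=\delta_n[G_{k_n}]$ is defined, and on $\K_{k_n}$ its second moment is at most $n$ and the error in Part~3 of Lemma~\ref{lem:amb} is at most $n^{-3/2}$. Each $\delta_n$ has finite variance under every $P_y$ and is unbiased for $\psi$ on $U$. The sequence is moderate, and it is efficient at every good point.

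It remains to choose $h$. In general, take real generators of the ideal of the Zariski closure $\mathcal V$ of $\eta(U)$. A point $\theta$ is good whenever $\eta(\theta)$ is a nonsingular point of $\mathcal V$ and $\eta'(\theta)$ has rank $\dim\mathcal V$. By generic smoothness, this holds outside the zero set of a nonzero polynomial.

If every coordinate of $\theta$ is complex identified, there is a tempered vector $\Psi$, real on $Y_0$, with $\Psi\{\eta(\theta)\}=\theta$ on $U$. Write $\eta=\eta_1/\eta_0$, where $\eta_1$ is a polynomial vector and $\eta_0$ is a polynomial without zeros on $U$. Take
\[
h(y)=\eta_0\{\Psi(y)\}\,y-\eta_1\{\Psi(y)\}.
\]
At $y=\eta(\theta)$ we get $h'=\eta_0(\theta)(\mathrm{Id}-\eta'\Psi')$ and $\Psi'\eta'=\mathrm{Id}$. The kernel of $h'$ is then the range of $\eta'$, so every point is good. \qed

\paragraph{Corollary~\ref{cor:emb}.}
If $\theta$ has an unbiased estimator, then $\Psi\{\eta(\theta)\}=\theta$ on $D_0$ for a holomorphic vector $\Psi$ on $Y$. So $\eta$ is injective on $D_0$ and its Jacobian has rank $p$. If $\theta_k\in D_0$ and $\eta(\theta_k)\to z\in Y$, then $\theta_k\to\Psi(z)$. This limit is mapped to $z$ and lies in the closure of $D_0$, hence in $D_0$. So $\eta$ is proper.

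Conversely, properness makes $D_0$ closed in $D$. It is also open, so $D=D_0$ and the coordinates of $\theta$ are holomorphic on $D$. Each nonempty fiber is a single point, near which $\eta$ has a holomorphic left inverse. The Taylor polynomials of this inverse show that every coordinate is composite to every order. Theorem~\ref{thm:main} now applies. \qed

\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=1pt\parsep=0pt}
\item Andrews, I. and Armstrong, T.~B. (2017). Unbiased instrumental variables estimation under known first-stage sign. \emph{Quantitative Economics}, 8:479--503.
\item Barankin, E.~W. (1949). Locally best unbiased estimates. \emph{Annals of Mathematical Statistics}, 20:477--501.
\item Bierstone, E. and Milman, P.~D. (1982). Composite differentiable functions. \emph{Annals of Mathematics}, 116:541--558.
\item Bj\"ork, J.-E. (1974). On extensions of holomorphic functions satisfying a polynomial growth condition on algebraic varieties in $\C^n$. \emph{Annales de l'Institut Fourier}, 24:157--165.
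\item Bochnak, J., Coste, M., and Roy, M.-F. (1998). \emph{Real Algebraic Geometry}. Springer.
\item Chang, W. and Kuchibhotla, A.~K. (2026). Sharp debiasing for smooth functional estimation in Banach spaces. arXiv:2604.01470.
\item Doss, H. and Sethuraman, J. (1989). The price of bias reduction when there is no unbiased estimate. \emph{Annals of Statistics}, 17:440--442.
\item Drton, M., Foygel, R., and Sullivant, S. (2011). Global identifiability of linear structural equation models. \emph{Annals of Statistics}, 39:865--886.
\item Drton, M. and Sullivant, S. (2007). Algebraic statistical models. \emph{Statistica Sinica}, 17:1273--1297.
\item Firth, D. (1993). Bias reduction of maximum likelihood estimates. \emph{Biometrika}, 80:27--38.
\item Glaeser, G. (1963). Fonctions compos\'ees diff\'erentiables. \emph{Annals of Mathematics}, 77:193--209.
\item Gouri\'eroux, C., Monfort, A., and Renault, E. (1993). Indirect inference. \emph{Journal of Applied Econometrics}, 8:S85--S118.
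\item Guerrier, S., Karemera, M., Orso, S., and Victoria-Feser, M.-P. (2020). Asymptotically optimal bias reduction for parametric models. arXiv:2002.08757.
\item Halmos, P.~R. (1946). The theory of unbiased estimation. \emph{Annals of Mathematical Statistics}, 17:34--43.
\item Hirano, K. and Porter, J.~R. (2015). Location properties of point estimators in linear instrumental variables and related models. \emph{Econometric Reviews}, 34:720--733.
\item Hironaka, H. (1964). Resolution of singularities of an algebraic variety over a field of characteristic zero. \emph{Annals of Mathematics}, 79:109--326.
\item H\"ormander, L. (1990). \emph{An Introduction to Complex Analysis in Several Variables}, 3rd edition. North-Holland.
\item Kagan, A.~M. and Palamodov, V.~P. (1967). Incomplete exponential families and unbiased minimum variance estimates, I. \emph{Teoriya Veroyatnostei i ee Primeneniya}, 12:39--50.
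\item Kamath, G., Mouzakis, A., Regehr, M., Singhal, V., Steinke, T., and Ullman, J. (2023). A bias-accuracy-privacy trilemma for statistical estimation. arXiv:2301.13334.
\item Koltchinskii, V. (2022). Estimation of smooth functionals in high-dimensional models: bootstrap chains and Gaussian approximation. \emph{Annals of Statistics}, 50:2386--2415.
\item Kuk, A.~Y.~C. (1995). Asymptotically unbiased estimation in generalized linear models with random effects. \emph{Journal of the Royal Statistical Society, Series B}, 57:395--407.
\item Linnik, Yu.~V. (1968). \emph{Statistical Problems with Nuisance Parameters}. American Mathematical Society.
\item Liu, R.~C. and Brown, L.~D. (1993). Nonexistence of informative unbiased estimators in singular problems. \emph{Annals of Statistics}, 21:1--13.
\item Olkin, I. and Pratt, J.~W. (1958). Unbiased estimation of certain correlation coefficients. \emph{Annals of Mathematical Statistics}, 29:201--211.
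\item Pearl, J. and Mackenzie, D. (2018). \emph{The Book of Why}. Basic Books.
\item Portnoy, S. (1977). Asymptotic efficiency of minimum variance unbiased estimators. \emph{Annals of Statistics}, 5:522--529.
\item Siciak, J. (1962). On some extremal functions and their applications in the theory of analytic functions of several complex variables. \emph{Transactions of the American Mathematical Society}, 105:322--357.
\item Siu, Y.-T. (1970). Holomorphic functions of polynomial growth on bounded domains. \emph{Duke Mathematical Journal}, 37:77--84.
\item Verdier, J.-L. (1976). Stratifications de Whitney et th\'eor\`eme de Bertini--Sard. \emph{Inventiones Mathematicae}, 36:295--312.
\item Washio, Y., Morimoto, H., and Ikeda, N. (1956). Unbiased estimation based on sufficient statistics. \emph{Bulletin of Mathematical Statistics}, 6:69--93.
\item Wijsman, R.~A. (1958). Incomplete sufficient statistics and similar tests. \emph{Annals of Mathematical Statistics}, 29:1028--1045.
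\item Zhang, Y., Ma, Y., Orso, S., Karemera, M., Victoria-Feser, M.-P., and Guerrier, S. (2022). Just identified indirect inference estimator: accurate inference through bias correction. arXiv:2204.07907.
\end{list}

\end{document}
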